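\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assump}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tO}{\widetilde O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
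\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\sfs}{\mathsf s}
\newcommand{\sfH}{\mathsf H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title{Kramers' law for stochastic Allen--Cahn equations\\
in dimensions one, two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the mean transition time between the two stable states of a
stochastic Allen--Cahn equation, including its prefactor, in space dimensions
one, two and three. In dimension three, this establishes the Eyring--Kramers
law for the dynamical $\Phi^4_3$ model. The formula holds for every size of the
domain, requires no nondegeneracy of the transition states, is uniform across
bifurcations, and has a relative error $O(\eps|\log\eps|^C)$ in the noise
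intensity $\eps$. The proof decomposes the invariant measure into nearly
Gaussian components, and estimates capacities by means of time reversal and
the comparison principle.
\end{abstract}

\noindent{\small{\it }\\
2020 {\it Mathematics Subject Classification.} 60H15, 60H17 (primary), 35K57,
60J45 (secondary).\\
{\it Keywords and phrases.} Metastability, Kramers' law, singular SPDEs,
$\Phi^4_3$ model, capacities, degenerate saddles, Carleman--Fredholm
determinant.}

\tableofcontents

\section{Introduction}

A metastable system remains for a very long time near one state before
switching abruptly to another. For a finite-dimensional gradient diffusion with
weak noise, the mean switching time obeys the Eyring--Kramers law. It is
exponentially large in the height of the energy barrier, and its prefactor is
determined by the Hessians of the potential at the initial minimum and at the
saddle. The exponent follows from large-deviation theory~\cite{FW}, and the
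prefactor was established in~\cite{BEGK}. Degenerate saddles were treated
in~\cite{BG10,AJV}.

This paper concerns the corresponding law for the equation
\begin{equation}\label{SPDE}
\mathrm d\phi_t=[\Delta\phi_t-U'(\phi_t)]\dd t+\sqrt{2\eps}\dd W_t
\end{equation}
on a $d$-dimensional domain of side $L$, with a double-well potential $U$ and
space-time white noise. For $d=1$, the exponent was found in~\cite{FJL}, and the
prefactor by Berglund and Gentz~\cite{BG13} and by Barret~\cite{Barret}. The
theorems of~\cite{BG13} cover all $L$, provided the period of the stationary
solutions increases with their energy. This hypothesis leaves a pitchfork
bifurcation and translation invariance as the only degeneracies. Up to
logarithms, the relative error there is $\eps^{1/2}$ away from the bifurcation
and $\eps^{1/4}$ at it. The result of~\cite{Barret}, and those of Brooks and Di
Ges\`u on the spectral gap~\cite{BD21,BD26}, concern nondegenerate saddles.

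For $d=2,3$, the equation has to be renormalised. For $d=2$, the symmetric
quartic potential and $L<2\pi$, the law was proved for Galerkin approximations
by Berglund, Di Ges\`u and Weber~\cite{BDW}, and for the limiting equation by
Tsatsoulis and Weber~\cite{TW}. For $d=3$, large-deviation principles are
known~\cite{HW,KM}, and Barashkov and Laarne~\cite{BL} computed the static
factor that enters transition-state theory for the related wave equation.
Kramers' law itself was raised as an open problem in~\cite{Ber20}, and to our
knowledge it has remained open. One obstacle is that the invariant measure is
singular with respect to the Gaussian free field.

We prove the law for $d=1,2,3$ and all $L$, without any hypothesis on the
transition states, and with relative error $O(\eps|\log\eps|^C)$. For $d=2,3$
the potential is quartic and need not be symmetric. For $d=1$ it is a general
smooth double well, so that we remove the period hypothesis of~\cite{BG13} and
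improve its error terms, at the price of more smoothness. The prefactor is a
ratio of two finite-dimensional integrals, which we evaluate in closed form in
the main cases.

The proof has three ingredients. First, a Hubbard--Stratonovich transformation
of finitely many modes, in the spirit of~\cite{BB}, writes the invariant measure
as a mixture of measures with convex action. We study these through their own
Langevin equations, a device used by Hairer and Steele for tail
bounds~\cite{HS}. This yields sharp Laplace asymptotics (for $d=2$,
compare~\cite{GST}). Second, the forward--backward decomposition of Lyons and
Zheng~\cite{LZ} shows that a test function of the type used in~\cite{BEGK} gives
the capacity up to a quadratic error. Third, the comparison principle replaces
both the Harnack inequalities and the large-deviation estimates of earlier
proofs. The pathwise analysis rests on the transformation of Jagannath and
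Perkowski~\cite{JP}.

Section~\ref{s:res} describes the model and states the results.
Section~\ref{s:out} reduces the main theorem to three propositions.
Section~\ref{s:det} deals with the deterministic system, and
Section~\ref{s:apr} with a priori estimates, including the Laplace asymptotics.
Capacities are estimated in Section~\ref{s:cap} and hitting times in
Section~\ref{s:hit}. The appendix contains the pathwise bounds.

\section{Results}\label{s:res}

\subsection{Parabolic SPDEs with bistable potential}

Let $\Lambda=(\R/L\Z)^d$ with $d\in\{1,2,3\}$ and $L>0$. For $d=1$ we also allow
$\Lambda=[0,L]$ with Neumann boundary conditions, which smooth functions are
then understood to satisfy. Let $W$ be a two-sided cylindrical Wiener process on
$L^2(\Lambda)$, and put $\cA=1-\Delta$.

\begin{assump}\label{ass}
If $d=1$, then $U\in C^\infty(\R)$, the function $U'$ has exactly three zeros
$u_-<u_0<u_+$, all simple, $U''$ is bounded below, and $uU'(u)\ge cu^4-C$ for
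some $c,C>0$. If $d\in\{2,3\}$, then $U(u)=\frac14u^4-\frac12u^2-Ju$ with
$27J^2<4$, and $u_-<u_0<u_+$ are again the zeros of $U'$.
\end{assump}

For $d=1$, the state space is $E=C(\Lambda)$ with the sup norm. For $d=2,3$, it
is the closure $E$ of the smooth functions in $\cC^{-3/5}$, where
$\cC^\alpha=B^\alpha_{\infty,\infty}$ carries its Littlewood--Paley norm. We
write $\|\cdot\|$ for the norm of $E$.

For $d=2,3$, let $\Pi_\delta$ be a Fourier cut-off at frequency $1/\delta$, and
let $X_\delta$ and $Y^{(2)}_\delta$ be the stationary solutions of
\[
\mathrm dX_\delta=-\cA X_\delta\dd t+\sqrt2\,\Pi_\delta\dd W,\qquad
(\partial_t+\cA)Y^{(2)}_\delta=X_\delta^2-a_\delta,\qquad a_\delta=\E X_\delta^2 .
\]
Set $b_\delta=\E[Y^{(2)}_\delta X_\delta^2]$ if $d=3$, and $b_\delta=0$ if
$d=2$. Then \eqref{SPDE} stands for the limit as $\delta\to0$ of
\begin{equation}\label{reg}
\mathrm d\phi=[\Delta\phi-U'(\phi)+(3\eps a_\delta-9\eps^2b_\delta)\phi]\dd t
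+\sqrt{2\eps}\,\Pi_\delta\dd W .
\end{equation}
The limit exists for all times and is a Feller process on $E$ with continuous
paths~\cite{DD,Hai,MW}. It inherits the comparison principle from~\eqref{reg}:
ordered initial conditions give ordered solutions.

\subsection{The deterministic equation}

For $\eps=0$, equation~\eqref{SPDE} is the $L^2$-gradient flow of
\[
V[u]=\int_\Lambda\Bigl[\tfrac12|\nabla u|^2+U(u)\Bigr],\qquad
\text{whose Hessian is}\quad H[u]=-\Delta+U''(u).
\]
The lowest eigenvalue $-\lambda[u]$ of $H[u]$ is simple, with a positive
normalised eigenfunction $e[u]$. The constants $u_\pm$ are stable, with open
basins of attraction $\cB_\pm\subset E$. Let $V_*$ be the least energy of a
stationary solution other than $u_\pm$, and let $\cS$ be the set of such
solutions with energy $V_*$. We call them \emph{transition states}. By
Lemma~\ref{l:det}, $\cS$ is compact, $V_*>V[u_\pm]$, and for $z\in\cS$ the
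operator $H[z]$ has exactly one negative eigenvalue. Its kernel is unrestricted.

If $K+\Delta$ is bounded, we set
\[
\Det K=\det(K\cA^{-1})\quad(d=1),\qquad \Det K={\det}_2(K\cA^{-1})\quad(d=2,3),
\]
where ${\det}_2(1+T)=\det[(1+T)\e^{-T}]$ is the Carleman--Fredholm determinant
of a Hilbert--Schmidt operator $T$~\cite{Simon}. If $\dim\ker K=k$, we set
$\Det'K=\lim_{t\to0}t^{-k}\Det(K+t)$.

Fix $M\ge10\sup(-U'')$. Let $P$ be the spectral projection of $-\Delta$ onto
$[0,M]$, and let $\cX$ be its range, a Euclidean space of finite dimension $n$.
The \emph{reduced potential} is
\begin{equation}\label{defF}
F(x)=\min_{u\in H^1}\Bigl\{V[u]+\frac M2|Pu-x|^2\Bigr\},\qquad x\in\cX .
\end{equation}
The functional in braces is uniformly convex, so it has a unique minimiser
$z_x$, which is smooth and depends smoothly on $x$. The map $P$ is a bijection
from the stationary solutions to the critical points of $F$. We write
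\[
H_x=H[z_x],\quad K_x=H_x+MP,\quad\lambda_x=\lambda[z_x],\quad e_x=e[z_x].
\]
Let $\cN$ and $\cN_-$ be sufficiently small neighbourhoods of $S=P\cS$ and of
$Pu_-$. On $\cN$ we have $\lambda_x>0$, and we define
\[
v_x=\lambda_x^{-1/2}Pe_x,\qquad\Sigma=\{x\in\cN:\ip{\nabla F(x)}{v_x}=0\}.
\]
The \emph{ridge} $\Sigma$ is a smooth hypersurface containing $S$ and transverse
to $v$. We denote its unit normal by $\mathbf n$ and its surface measure by
$\mathrm d\Sigma$.

\subsection{Main results}

For $\rho>0$, let $\tau_+=\inf\{t>0:\|\phi_t-u_+\|<\rho\}$. Define
\begin{align}
I_-(\eps)&=\int_{\cN_-}\frac{\e^{-F(x)/\eps}}{\sqrt{\Det K_x}}\dd x,\\
I_*(\eps)&=\sqrt{2\pi\eps}\int_\Sigma\frac{\lambda_x}{2\pi}\,
\frac{|\ip{v_x}{\mathbf n_x}|}{|\ip{v_x}{\nabla^2F(x)v_x}|^{1/2}}\,
\frac{\e^{-F(x)/\eps}}{\sqrt{\Det K_x}}\dd\Sigma(x).
\end{align}
To describe bifurcations, we embed $U$ in the family $U_\beta=(1+\beta)U$ if
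$d=1$, and $U_\beta=U-\frac12\beta u^2$ if $d=2,3$. By scaling, varying $\beta$
plays the role of varying $L$.

\begin{theorem}[Kramers' law]\label{main}
Let $d\in\{1,2,3\}$ and $L>0$, and let Assumption~\ref{ass} hold. There is a
constant $C$ such that for all sufficiently small $\rho$ and all $u\in\cB_-$,
\begin{equation}\label{law}
\E_u[\tau_+]=\frac{I_-(\eps)}{I_*(\eps)}\,
\bigl[1+O(\eps|\log\eps|^C)\bigr]\qquad\text{as }\eps\to0 .
\end{equation}
The error is uniform for $\|u-u_-\|<\rho$. It is also uniform for $|\beta|$ small
when $U$ is replaced by $U_\beta$, with $M$, $\cN$ and $\cN_-$ kept fixed.
\end{theorem}

\begin{cor}[Nondegenerate families of transition states]\label{c:MB}
Assume that $\cS$ is a finite disjoint union of compact manifolds $\cS_i$ of
dimensions $k_i\ge0$, and that $\ker H[z]=T_z\cS_i$ for $z\in\cS_i$. Then, with
$\mathrm{vol}$ the volume induced by $L^2(\Lambda)$,
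\[
\frac1{\E_u[\tau_+]}=\sum_i\int_{\cS_i}\frac{\lambda[z]}{2\pi}
\biggl(\frac{\Det H[u_-]}{|\Det'H[z]|}\biggr)^{1/2}
\frac{\mathrm{dvol}(z)}{(2\pi\eps)^{k_i/2}}\;
\e^{-(V_*-V[u_-])/\eps}\bigl[1+O(\eps|\log\eps|^C)\bigr].
\]
\end{cor}

For $d=1$, this contains the formulas of~\cite{BG13} away from the bifurcation.
For the symmetric potential in higher dimension, we obtain the following.

\begin{cor}[Symmetric quartic potential]\label{c:sym}
Let $d\in\{2,3\}$ and $J=0$.
\begin{enumerate}
\item If $L<2\pi$, then, with $\varkappa_k=(2\pi|k|/L)^2$,
\[
\E_u[\tau_+]=2\pi\biggl(\prod_{k\in\Z^d}\frac{|\varkappa_k-1|}{\varkappa_k+2}\,
\e^{3/(\varkappa_k+1)}\biggr)^{1/2}\e^{L^d/4\eps}
\bigl[1+O(\eps|\log\eps|^C)\bigr].
\]
\item If $L=2\pi$ and the potential is $U_\beta$ with $\beta=O(\sqrt\eps)$, then
\[
\E_u[\tau_+]=\frac{(2\pi)^{d+1}\eps^{d/2}}{\Theta(\beta/\sqrt\eps)}
\biggl(\frac{|\Det'(-\Delta-1)|}{\Det(-\Delta+2)}\biggr)^{1/2}
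\e^{L^d(1+\beta)^2/4\eps}\bigl[1+O(\sqrt\eps)\bigr],
\]
where $\Theta(a)=\int_{\ker(\Delta+1)}
\exp\bigl(\frac a2\|y\|_{L^2}^2-\frac14\|y\|_{L^4}^4\bigr)\dd y$.
\item If $2\pi<L\le2\sqrt2\,\pi$, let $z$ be the one-dimensional stationary
solution of minimal period $L$, viewed as a function of the first coordinate.
Then
\[
\E_u[\tau_+]=\frac{2\pi}{\lambda[z]}\,
\frac{\sqrt{2\pi\eps}}{d\,L\|\nabla z\|_{L^2}}
\biggl(\frac{|\Det'H[z]|}{\Det(-\Delta+2)}\biggr)^{1/2}
\e^{(V[z]-V[u_-])/\eps}\bigl[1+O(\eps|\log\eps|^C)\bigr].
\]
\end{enumerate}
\end{cor}

The second counterterm in~\eqref{reg} does not appear in these formulas, as
anticipated in~\cite{Ber20}. Adding a constant to $b_\delta$ moves the barrier by
an amount of order $\eps^2$, so we expect the power of $\eps$ in the error
of~\eqref{law} to be optimal. For $d\ge2$, we have not identified $\cS$ when
$L>2\sqrt2\,\pi$ or $J\ne0$. This is a question about the elliptic equation
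alone, and Theorem~\ref{main} holds whatever its answer.

\section{Outline of the proof}\label{s:out}

We put $\sigma=\sqrt\eps$ and $\ell=|\log\eps|$, and always take $\eps$ small.
Constants $c,C>0$ do not depend on $\eps$ and may change from line to line. The
notation $a=\tO(b)$ means $|a|\le C\ell^Cb$. The standard normal distribution
function is denoted by $\Phi$. Until Section~\ref{s:par}, we take $\beta=0$.

\subsection{Potential theory}

The process has a reversible probability measure $\mu$ (Lemma~\ref{l:rev}). We
observe it at integer times, and let $Q$ be the resulting transition operator.
Let $A$ and $B$ be the open balls of radius $\rho$ around $u_-$ and $u_+$, with
$\rho$ so small that $\bar A\subset\cB_-$ and $\bar B\subset\cB_+$. Set
\[
\hat\tau_D=\inf\{j\in\N_0:\phi_j\in D\},\qquad t_D(u)=\E_u[\hat\tau_D],\qquad
h(u)=\PP_u(\hat\tau_A<\hat\tau_B).
\]
The Dirichlet form and the capacity are
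$\cD(f,g)=\ip f{(1-Q)g}_{L^2(\mu)}$ and $\capa=\cD(h,h)$. The function $(1-Q)h$
vanishes outside $A\cup B$ and is nonnegative on $A$, while $(1-Q)t_D=1$ outside
$D$. If $t_B$ is bounded, then evaluating $\cD(h,h)$, and evaluating
$\cD(h,t_B)$ and $\cD(h,t_{A\cup B})$ in two ways, gives
\begin{equation}\label{pot}
\capa=\int_A(1-Q)h\dd\mu,\qquad
\int_At_B\,(1-Q)h\dd\mu=\int h\dd\mu=\mu(A)+\int_AQt_{A\cup B}\dd\mu .
\end{equation}

\subsection{Decomposition of the invariant measure}

Let $\phi$ have law $\mu$, let $\zeta$ be an independent standard Gaussian vector
in $\cX$, and put $x=P\phi+\sigma\zeta/\sqrt M$. The law of $(x,\phi)$ is
$\pi_\eps(x)\dd x\,\nu_x(\mathrm d\phi)$, where the probability measures $\nu_x$
and the density $\pi_\eps$ are determined by
\begin{equation}\label{mix}
\pi_\eps(x)\,\nu_x(\mathrm d\phi)=\Bigl(\frac M{2\pi\eps}\Bigr)^{n/2}
\e^{-M|P\phi-x|^2/2\eps}\mu(\mathrm d\phi).
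\end{equation}
Formally, the action of $\nu_x$ is the convex functional in~\eqref{defF}. We will
show that $\nu_x$ is close to a Gaussian measure centred at $z_x$.

\subsection{Proof of the main result}

The next three propositions are proved in Sections~\ref{s:apr}, \ref{s:cap}
and~\ref{s:hit}, respectively.

\begin{prop}[Laplace asymptotics]\label{p:lap}
There are numbers $c_\eps\ge c\,\e^{\min F/\eps}$ such that, locally uniformly in
$x$,
\[
\pi_\eps(x)=c_\eps(\Det K_x)^{-1/2}\e^{-F(x)/\eps}[1+\tO(\eps)].
\]
For every $k$, the mass of $\pi_\eps$ outside a suitable fixed ball is at most
$\e^{-k/\eps}$. Moreover, $\mu(A)=c_\eps I_-[1+\tO(\eps)]$.
\end{prop}

\begin{prop}[Capacity]\label{p:cap}
We have $\capa=c_\eps I_*[1+\tO(\eps)]$.
\end{prop}

\begin{prop}[Loss of memory]\label{p:hit}
The number $T_*=\sup_Et_B$ is finite, and $\sup_AQt_{A\cup B}\le\e^{-c/\eps}$.
For each $u\in\cB_-$, and uniformly for $u\in A$, both $t_B(u)$ and
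$\E_u[\tau_+]$ equal $T_*[1+O(\eps)]+O(\ell^2)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
By~\eqref{pot}, the ratio $\int h\dd\mu/\capa$ is an average of $t_B$ over $A$.
The three propositions thus give
\[
T_*[1+O(\eps)]+O(\ell^2)=\frac{I_-}{I_*}[1+\tO(\eps)].
\]
Since $F\ge V_*>V[u_-]$ on $\Sigma$ (Section~\ref{s:det}), the right-hand side
is exponentially large, and \eqref{law} follows from Proposition~\ref{p:hit}.
Uniformity in $\beta$ is checked in Section~\ref{s:par}.
\end{proof}

\section{Deterministic system}\label{s:det}

\subsection{Transition states}

The first lemma uses classical monotonicity arguments, as in~\cite{Matano}.

\begin{lemma}\label{l:det}
\begin{enumerate}
\item[(a)] The stationary solutions $z\ne u_\pm$ form a compact set of smooth
functions with values in $[u_-,u_+]$, and they all satisfy $\lambda[z]>0$.
\item[(b)] For such $z$, every continuous $u>z$ lies in $\cB_+$, and every
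continuous $u<z$ lies in $\cB_-$. If $u\ge u'\in\cB_+$, then $u\in\cB_+$, and
symmetrically for $\cB_-$.
\item[(c)] We have $V[u_\pm]<V_*$, and every smooth $u\notin\cS$ with
$V[u]\le V_*$ lies in $\cB_-\cup\cB_+$.
\item[(d)] For $z\in\cS$, the operator $H[z]$ has exactly one negative
eigenvalue.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Compactness follows from the maximum principle, elliptic regularity and the
nondegeneracy of $u_\pm$. Clearly $\lambda[u_0]>0$. If $z$ is periodic and
nonconstant, some $\partial_iz$ is a sign-changing element of $\ker H[z]$, so
$0$ is not the lowest eigenvalue. In the Neumann case, $z'$ is a Dirichlet
eigenfunction with eigenvalue $0$, and the lowest Neumann eigenvalue is strictly
smaller.

(b) For small $\eta>0$, the function $z+\eta e[z]$ is a strict subsolution. Its
orbit increases to a stationary solution $\tilde z$. If $\tilde z\ne u_+$, then
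by (a) $\tilde z-\tilde\eta e[\tilde z]$ is a supersolution above $z+\eta e[z]$
for small $\tilde\eta>0$, which prevents this convergence. So $\tilde z=u_+$.
Large constants also lie in $\cB_+$, and the claims follow by comparison.

(c) The energy decreases along the orbits just described, so $V[u_\pm]<V_*$. If
$u$ is not stationary and $V[u]\le V_*$, its orbit accumulates at stationary
solutions of energy less than $V_*$, that is, at $u_-$ or $u_+$.

(d) Suppose $\tilde e$ is a second normalised eigenfunction with negative
eigenvalue. For small $\eta$, the arc $z+\eta(e[z]\cos t+\tilde e\sin t)$,
$0\le t\le\pi$, has energy below $V_*$. By (b) and (c), it is covered by the
disjoint open sets $\cB_\pm$ and meets both, which is impossible.
\end{proof}

\subsection{The reduced potential}

We have $K_x\ge9\sup(-U'')$. Differentiating~\eqref{defF}, and writing $z'$ for
the derivative of $x\mapsto z_x$, we find
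\begin{equation}\label{Fder}
\nabla F=M(x-Pz_x)=\nabla V[z_x],\qquad z'=MK_x^{-1}P,\qquad
\nabla^2F=M-M^2PK_x^{-1}P .
\end{equation}
Near $S$, define
\[
s(x)=-\ip{\nabla F(x)}{v_x},\qquad\omega_x=\lambda_x^{1/2}e_x,\qquad
q_x=\ip{\omega_x}{K_x^{-1}\omega_x}\le\tfrac19 .
\]
From $MPe_x=(K_x+\lambda_x)e_x$ we obtain
\begin{equation}\label{ident}
\nabla^2F\,v=-(z')^*\omega,\qquad
\ip\omega{z'v}=-\ip v{\nabla^2F\,v}=1+q,\qquad
\nabla s=(z')^*\omega-(v')^*\nabla F .
\end{equation}
In particular $\ip{\nabla s}v=1+q$ on $S$. Hence $\Sigma=\{s=0\}$ is a smooth
hypersurface transverse to $v$. By Lemma~\ref{l:det}(d), we may also assume that
the second eigenvalue of $H_x$ is at least $-\lambda_x/4$ on $\cN$.

\begin{lemma}[Growth of the reduced potential]\label{l:s}
If $\cN$ is small enough, then $s$ and $\omega$ extend from $\cN$ to smooth
compactly supported functions on $\cX$ such that $q\le\frac18$ everywhere,
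$\omega=0$ and $\pm s>0$ near $Pu_\pm$, and
\begin{equation}\label{grow}
F+\tfrac7{10}s^2-V_*\ge
\begin{cases}c\,(s^2+|\nabla F|^2)&\text{on }\cN,\\
c&\text{outside }\cN.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Choose $\eta>0$, and then a neighbourhood $\cN'$ of $S$, such that for
$x\in\cN'$ the function $t\mapsto V[z_x+te_x]$ has second derivative at most
$-\frac34\lambda_x$ on $[-\eta,\eta]$, and $z_x\pm\eta e_x\in\cB_\pm$. Its
derivative at $0$ is $-\lambda_x^{1/2}s(x)$, so it is bounded by
$V[z_x]+\frac23s(x)^2$. Some point of the segment lies in neither basin, and has
energy at least $V_*$ by Lemma~\ref{l:det}(c). As $V[z_x]\le F(x)$, we get
\begin{equation}\label{Psi}
\Psi:=F+\tfrac23s^2-V_*\ge0\qquad\text{on }\cN'.
\end{equation}
A smooth nonnegative function satisfies $|\nabla\Psi|^2\le C\Psi$ on
$\cN\Subset\cN'$. This gives the first bound in~\eqref{grow}.

By Lemma~\ref{l:det}(c), the set $\{F\le V_*\}\setminus S$ is the disjoint union
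of the relatively open sets $C_\pm$ on which $z_x\in\cB_\pm$. Let
$x\in C_\pm\cap\cN'$. If $s(x)=0$, then $\Psi(x)=0$, so $\nabla F(x)=0$ and
$x\in S$, which is excluded. If $s(x)>0$, then $V$ decreases along the segment
from $z_x$ to $z_x+\eta e_x$, so this segment lies in $\cB_+$. The case $s(x)<0$
is symmetric. Hence $\pm s>0$ on $C_\pm\cap\cN'$.

Since $F$ is coercive, the sets $C_\pm\setminus\cN$ are disjoint and compact.
Let $s_1$ be smooth, compactly supported and equal to $\pm k$ on them, with $k$
large. Let $\chi_0$ be a cut-off equal to $1$ on $\cN$ and supported in $\cN'$.
Replace $s$ by $\chi_0s+(1-\chi_0)s_1$ and $\omega$ by $\chi_0\omega$. On
$C_\pm\cap\cN'$ this does not decrease $|s|$. Therefore $F+\frac7{10}s^2>V_*$
outside $\cN$, and the second bound follows by coercivity.
\end{proof}

\subsection{Evaluation of the integrals}

\begin{proof}[Proof of Corollary~\ref{c:MB}]
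By~\eqref{grow}, $F|_\Sigma$ attains its minimum $V_*$ exactly on $S$. Let
$x\in S$ and $\sfH=\nabla^2F(x)$. By~\eqref{Fder}, $z'$ maps $\ker\sfH$ onto
$\ker H_x$. By~\eqref{ident}, $T_x\Sigma=(\sfH v)^\perp$, so the splitting
$\cX=\R v\oplus T_x\Sigma$ is $\sfH$-orthogonal. Writing $\det'$ for the product
of the nonzero eigenvalues, we obtain
\[
{\det}'(\sfH|_{T_x\Sigma})\,|\ip v{\sfH v}|=\ip v{\mathbf n}^2\,|{\det}'\sfH| .
\]
The minimum is nondegenerate in the directions normal to $S$, and Laplace's
method gives
\[
I_*=\sum_i(2\pi\eps)^{(n-k_i)/2}\e^{-V_*/\eps}\int_{P\cS_i}
\frac{\lambda_x}{2\pi}\bigl(\Det K_x\,|{\det}'\sfH|\bigr)^{-1/2}\dd x\,
[1+O(\eps)].
\]
By the product rule for determinants, there is a constant $C_0$, independent of
$x$ and $t$, such that
\[
\Det(H_x+t)=C_0\Det(K_x+t)\det\nolimits_{\cX}\bigl(1-MP(K_x+t)^{-1}P\bigr).
\]
The last matrix is $M^{-1}(\sfH+t(z')^*z')+O(t^2)$. Thus
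$\Det'H_x=C_0M^{-n}\Det K_x\,\det'\sfH\;\mathsf j^2$, where $\mathsf j$ is the
Jacobian of $z'$ on $\ker\sfH$. Now $\mathsf j\dd x=\mathrm{dvol}$. The same
computation applies to $I_-$, and the constants cancel in the ratio.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:sym}]
We first identify $\cS$ for $L\le2\sqrt2\,\pi$. Let $z\in\cS$, let
$a=(L/2,\dots,L/2)$, and let $\tilde z=-z(\cdot+a)\in\cS$. The difference
$w=z-\tilde z$ is $a$-periodic and solves
\[
(-\Delta-1+z^2+z\tilde z+\tilde z^2)w=0 .
\]
Suppose $w\not\equiv0$. Then $w$ changes sign, by the strong maximum principle
and Lemma~\ref{l:det}(b). So the second eigenvalue of this operator on
$a$-periodic functions is at most $0$. But nonconstant $a$-periodic Fourier
modes have $|k|^2\ge2$, and $z^2+z\tilde z+\tilde z^2>0$ almost everywhere by
analyticity. The second eigenvalue therefore exceeds $2(2\pi/L)^2-1\ge0$, a
contradiction. Hence $z(\cdot+a)=-z$.

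For $y\in\Lambda$ and $\vartheta\in\{\pm1\}^d$, the function
$t\mapsto z(y+t\vartheta)$ on $\R/L\Z$ is then antiperiodic, meaning that it
changes sign under the shift by $L/2$. The average of its one-dimensional energy
over $y$ and $\vartheta$ is $L^{1-d}V[z]$. The one-dimensional transition states
are $0$ if $L\le2\pi$, and otherwise the translates of the solution of minimal
period $L$, whose Hessian has a one-dimensional kernel~\cite[Section~2.2]{BG13}.
They are antiperiodic. They are also the only minimisers of the energy among
antiperiodic functions, since a minimiser is a stationary solution other than
$\pm1$. As they give stationary solutions on $\Lambda$, the minimality of $V[z]$
forces every $t\mapsto z(y+t\vartheta)$ to be one of them.

For $L\le2\pi$ this means $\cS=\{0\}$, and Corollary~\ref{c:MB} gives part~1.
For $L>2\pi$, the first integral shows that $(\vartheta\cdot\nabla z)^2$ does not
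depend on $\vartheta$. Thus $\partial_iz\,\partial_jz=0$ for $i\ne j$, and by
analyticity $z$ depends on one coordinate. So $\cS$ consists of $d$ circles of
length $L\|\nabla z\|_{L^2}$. The one-dimensional Hessian is nonnegative on
antiperiodic functions, with a one-dimensional kernel. Its ground state $e$ is
$L/2$-periodic, and its quadratic form at $e\cos(2\pi t/L)$ and at
$e\sin(2\pi t/L)$ sums to $(2\pi/L)^2-\lambda[z]$. This number is therefore
positive. By separation of variables, $\ker H[z]$ is one-dimensional, and part~3
follows from Corollary~\ref{c:MB}.

In part~2, $F$ is even and $s$ is odd. Hence on $\Sigma$ the constant mode of $x$
is $O(|x|^3)$, and
$F(x)=\frac12\ip x{\nabla^2F(0)x}+\frac14\|z'_0x\|_{L^4}^4+O(|x|^6)$. On
$\ker(\Delta+1)$ we have $\nabla^2F(0)=-\beta+O(\beta^2)$ and $z_0'=1+O(\beta)$.
Integrate the other, nondegenerate, directions of $\Sigma$ by Laplace's method.
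This leaves an integral over $y\in\ker(\Delta+1)$ with phase
\[
-\tfrac\beta2\|y\|_{L^2}^2+\tfrac14\|y\|_{L^4}^4
+O(\beta^2|y|^2+|\beta||y|^4+|y|^6).
\]
Its amplitude is even in $y$, so it is constant up to a relative error
$O(|\beta|+|y|^2+\eps)$. Rescaling $y$ by $\eps^{1/4}$ and computing the
determinants as above gives the claim.
\end{proof}

\section{A priori estimates}\label{s:apr}

\subsection{Pathwise bounds}

We consider~\eqref{SPDE} with an additional drift,
\begin{equation}\label{ext}
\mathrm d\phi=[\Delta\phi-U'(\phi)+g-mP\phi]\dd t+\sqrt2\,\sigma\dd W,\qquad
\phi_0=u,
\end{equation}
renormalised as before. Here $m\in\{0,M\}$, $g$ is a bounded deterministic
function of time with values in $\cX$, and $\sigma$ may have either sign. Let $X$
be the stationary solution of $\mathrm dX=-\cA X\dd t+\sqrt2\dd W$. The following
result is proved in Appendix~\ref{app}.

\begin{prop}\label{p:path}
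There is a random variable $N\ge1\vee\sup_{t\in[0,1]}\|X_t\|$, invariant under
$W\mapsto-W$ and satisfying $\PP(N>t)\le C\e^{-ct^2}$, such that almost surely
\eqref{ext} has a solution on $[0,1]$ for all data, and for every $R$:
\begin{enumerate}
\item[(a)] If $|\sigma|N+\|g\|_\infty\le R$, then
$\|\phi_1-\sigma X_1\|_\infty\le C_R$ for every $u\in E$.
\item[(b)] On the set $|\sigma|N+\|u\|+\|g\|_\infty\le R$, both
$\phi\in C([0,1];E)$ and $\phi_1-\sigma X_1\in C(\Lambda)$ are smooth functions
of $(\sigma N,u,g)$, with derivatives bounded by deterministic constants. The
derivatives are the limits of those of the regularised solutions.
\end{enumerate}
For $\sigma=0$, $\phi$ is the deterministic solution. The solution is invariant
under $(\sigma,W)\mapsto(-\sigma,-W)$.
\end{prop}

Let $N_j$ be the corresponding variable for the interval $[j,j+1]$. Suppose that
$z$ is a deterministic stationary solution of~\eqref{ext} for $g=g_0$, and put
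$K=H[z]+mP$ and $y=\phi-z$. For constant $g$, Taylor's formula gives
\begin{equation}\label{taylor}
y_{j+1}=\e^{-K}y_j+\sigma\Xi_j+\int_0^1\e^{-tK}(g-g_0)\dd t+R_j,\qquad
\|R_j\|_\infty\le C\delta_j^2,
\end{equation}
as long as $\delta_j=\sigma N_j+\|y_j\|+|g-g_0|\le1$. Here
$\Xi_j=\sqrt2\int_j^{j+1}\e^{-(j+1-t)K}\dd W_t$ satisfies $\|\Xi_j\|\le CN_j$.
The remainder $R_j$ is Lipschitz in $(y_j,g)$ with values in $C(\Lambda)$ and
constant $C\delta_j$. At intermediate times the analogous expansion holds in $E$.
By parabolic smoothing, spectral bounds for $\e^{-tK}$ on $L^2$ hold, up to a
constant, on $E$ and on $C(\Lambda)$.

For $z=u_-$ and $m=0$, the norm of $\e^{-K}$ on $E$ is $\e^{-U''(u_-)}<1$. So if
$\rho$ and $\sigma N_j/\rho$ are small, the time-one map of~\eqref{SPDE} is a
strict contraction of $A$ into itself. The same holds for $B$.

\begin{lemma}\label{l:track}
Let $\cK\subset\cB_+$ be compact. There are $r>0$ and $T\in\N$ with the following
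property. If $u\ge u'$ for some $u'$ within distance $r$ of $\cK$, then on the
event $\sigma\max_{j\le T}N_j\le r$, the solution of~\eqref{SPDE} starting at $u$
avoids $A$ during $[0,T+1]$ and lies in $B$ during $[T,T+1]$. The symmetric
statement holds for $\cK\subset\cB_-$.
\end{lemma}

\begin{proof}
For fixed $T$ and small $r$, Proposition~\ref{p:path}(b) shows that the solution
starting at $u'$ stays close to the deterministic orbits of $\cK$, hence in
$\cB_+$. By comparison, so does $\phi$. By Proposition~\ref{p:path}(a),
$\phi_1\le\sigma X_1+R$ for a fixed constant $R>u_+$. So $\phi_T$ lies between two
solutions that follow deterministic orbits converging to $u_+$. For $T$ large and
then $r$ small, both are as close as we wish to $\sigma X_T+u_+$ in the sup norm.
The same is then true of $\phi_T$, and we apply Proposition~\ref{p:path}(b) once
more.
\end{proof}

The event in the lemma has probability at least $1-\e^{-c/\eps}$.

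\subsection{Time reversal}

For a function $f$ of the field, with $L^2$-gradient $\nabla f$, and for $T>0$,
set
\[
\cM^f=\sqrt{2\eps}\int_0^T\ip{\nabla f(\phi_t)}{\mathrm dW_t},\qquad
\cR^f=f(\phi_T)-f(\phi_0)-\cM^f .
\]
We call $f$ \emph{regular} if it is a smooth function on $H^{-1}(\Lambda)$,
bounded and with bounded derivative.

\begin{lemma}\label{l:rev}
There is a probability measure $\mu$ on $E$ with the following property. Let
$g\in\cX$ and $G(\phi)=\frac m2|P\phi|^2-\ip g\phi$. Then $\e^{-G/\eps}\mu$ is
finite. If \eqref{ext} is started from its normalisation, then for all $T$ and
all regular $f$,
\begin{equation}\label{rev}
\bigl((\phi_t)_{t\le T},\cR^f\bigr)\quad\text{and}\quad
\bigl((\phi_{T-t})_{t\le T},\cR^f\bigr)\quad\text{have the same law.}
\end{equation}
\end{lemma}

\begin{proof}
It suffices to treat smooth vector-valued $f$ depending on finitely many Fourier
modes, since regular $f$ follow by approximation. We may take $J=0$, because $J$
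can be included in $g$.

Let first $G=0$. For $d\le2$, the Gibbs measure is reversible, and by It\^o's
formula $\cR^f$ is the time integral of a function of $\phi_t$~\cite{Funaki,DD,RZZ}.
This gives~\eqref{rev}. For $d=3$, we use two known facts about the lattice
approximations, which are finite-dimensional gradient diffusions driven by the
cell averages of $W$. For every coupling constant and mass, their Gibbs measures
converge weakly in $\cC^{-1/2-\kappa}$, for small $\kappa>0$, to an invariant
measure $\mu$ (\cite[Theorem~2.2]{HS}, based on~\cite{GH}). Their solutions
converge in probability, locally uniformly in $t>0$, when the initial conditions
converge~\cite[Theorem~1.1]{HM}. Hence the Fourier modes of the stationary
lattice processes converge in law, jointly with the noise. So do the stochastic
integrals~\cite{KP}. Property~\eqref{rev} holds on the lattice by It\^o's formula,
and passes to the limit.

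For general $G$, Girsanov's theorem shows that the law of~\eqref{ext} is obtained
from that of~\eqref{SPDE} through the density
\[
Z=\exp\Bigl(-\frac{\cM^G}{2\eps}
-\frac1{4\eps}\int_0^T|\nabla G(\phi_t)|^2\dd t\Bigr).
\]
Indeed, this is classical for the regularised equations, since $\Pi_\delta$ is
the identity on $\cX$. It passes to the limit after restricting to paths on which
$P\phi$ is bounded, and neither equation explodes. Now
\[
\e^{-G(\phi_0)/\eps}Z=\exp\Bigl(-\frac{G(\phi_0)+G(\phi_T)-\cR^G}{2\eps}
-\frac1{4\eps}\int_0^T|\nabla G(\phi_t)|^2\dd t\Bigr)
\]
is invariant under reversal. So is the amount
$-\int_0^T\ip{\nabla f}{\nabla G}\dd t$ by which $\cR^f$ changes. This
proves~\eqref{rev} for the $\sigma$-finite initial measure $\e^{-G/\eps}\mu$,
which is in particular invariant. By Proposition~\ref{p:path}(a), there is an $R$
such that $\PP_u(|P\phi_1|\le R)\ge\frac12$ for all $u$. The total mass is
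therefore at most twice the mass of $\{|P\phi|\le R\}$, which is finite.
\end{proof}

In particular, $\nu_x$ is invariant for~\eqref{ext} with $m=M$ and $g=Mx$.

\subsection{Laplace asymptotics for the invariant measure}

Let $\varrho_x$ be the diagonal of the kernel of $K_x^{-1}$ if $d=1$, and of
$K_x^{-1}-\cA^{-1}$ if $d=2,3$. These operators are of trace class, and
differentiating the determinant gives
\begin{equation}\label{dDet}
\nabla\log\Det K_x=(z'_x)^*\bigl(U'''(z_x)\varrho_x\bigr).
\end{equation}

\begin{lemma}[Expansion of $\nu_x$]\label{l:exp}
Let $p$ range over a bounded subset of $\cX$. There is an $r>0$ such that for
$|x-p|\le r$ one can construct a field $\phi$ of law $\nu_x$, a variable
$N_*\ge1$ with $\PP(N_*>t)\le C\ell^2\e^{-ct^2}$, and random homogeneous
polynomials $\Upsilon_k(\sigma,x-p)$ of degrees $k=1,2,3$ with the following
properties. Let $\delta=\sigma N_*+|x-p|$.
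\begin{enumerate}
\item[(a)] $\|\Upsilon_k\|\le C\delta^k$, and
$\|\phi-z_p-\Upsilon_1-\Upsilon_2-\Upsilon_3\|\le C\delta^4$ if $\delta\le r$.
\item[(b)] $\Upsilon_1=\sigma\psi+z'_p(x-p)$, where $\psi$ is centred Gaussian with
covariance $K_p^{-1}$.
\item[(c)] The law of $(N_*,\Upsilon_1,\Upsilon_2,\Upsilon_3)$ is unchanged if
$\sigma$ is replaced by $-\sigma$ in the $\Upsilon_k$.
\item[(d)] $\E\,P\Upsilon_2(\sigma,0)
=-\frac\eps2PK_p^{-1}\bigl(U'''(z_p)\varrho_p\bigr)+O(\eps^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $K=K_p$ and $j_0=\lceil\ell^2\rceil$. Let $\psi_t$ be the stationary
solution of $\mathrm d\psi=-K\psi\dd t+\sqrt2\dd W$, and put
$N_*=\|\psi_0\|+\max_{j<j_0}N_j$. Consider~\eqref{ext} with $m=M$ and $g=Mx$. In
the equivalent norm $\sup_{j\ge0}\e^{cj}\|\e^{-jK}y\|$, the operator $\e^{-K}$ is a
strict contraction. By~\eqref{taylor}, there is a small ball around $z_p$ which
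the time-one maps send into itself and contract by a fixed factor, whenever
$\delta\le r$ and $r$ is small.

Let $\tilde\phi$ be the solution starting at $z_p+\sigma\psi_0+z'_p(x-p)$. By the
chain rule, each derivative of $\tilde\phi_j$ with respect to $(\sigma N_*,x-p)$
obeys a contracting linear recursion in $j$, whose source is a polynomial in the
derivatives of lower order. By induction on the order, these derivatives are
bounded uniformly in $j\le j_0$. Let $\Upsilon_k$ be the Taylor terms of
$\tilde\phi_{j_0}$ at $(0,0)$. Then (a) holds for $\tilde\phi_{j_0}$, and (b) holds
with $\psi=\psi_{j_0}$. The symmetry $W\mapsto-W$ gives~(c).

Now let $\phi_t$ be the solution started from $\nu_x$. The deterministic equation
is the gradient flow of a uniformly convex functional. By smoothing, it converges
to $z_x$ in $E$, uniformly on bounded sets. By Proposition~\ref{p:path}, $\phi_t$
therefore enters the above ball within a bounded time if $\delta\le r$, after
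decreasing $r$. Hence $\|\phi_{j_0}-\tilde\phi_{j_0}\|\le C\e^{-c\ell^2}$, and we
take $\phi=\phi_{j_0}$.

For (d), expanding the regularised equation gives
\[
\Upsilon_2(\sigma,0)=-\frac\eps2\int_0^{j_0}\e^{-(j_0-t)K}
\bigl[U'''(z_p)(\psi_t^2-a)\bigr]\dd t,
\]
where $a$ is the Wick constant ($a=0$ if $d=1$). If $d=1$, then
$\E\psi_t^2=\varrho_p$. If $d=2,3$ and $\Pi$ is the cut-off, then $\E\psi_t^2-a$ is
the diagonal of
\[
2\int_0^\infty\bigl(\e^{-tK}\Pi^2\e^{-tK}-\e^{-t\cA}\Pi^2\e^{-t\cA}\bigr)\dd t .
\]
By Duhamel's formula, the trace norm of $\e^{-tK}-\e^{-t\cA}$ is at most
$Ct^{1-d/2}\e^{-ct}$, which is integrable. So the integral converges in trace
norm to $K^{-1}-\cA^{-1}$ as the cut-off is removed, and its diagonal converges
to $\varrho_p$ in $L^1$. The moment bounds are uniform in the cut-off, and (d)
follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lap}]
Let $x$ range over a bounded set. By stationarity and
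Proposition~\ref{p:path}(a), there is an $R$ such that
$\nu_{\tilde x}(|P\phi|\le R)\ge\frac12$ whenever $|\tilde x-x|\le1$. The density
of $\nu_{\tilde x}$ with respect to $\nu_x$ is proportional to
$\e^{M\ip{\tilde x-x}\phi/\eps}$. Taking $\tilde x-x=\eps y/M$ with $|y|=1$ gives
$\int\e^{\ip y\phi}\dd\nu_x\le2\e^R$. Thus $P\phi$ has bounded moments under
$\nu_x$.

Apply Lemma~\ref{l:exp} with $p=x$. The event $N_*>\ell$ contributes
$O(\e^{-c\ell^2})$ to the mean of $P\phi$, and $\Upsilon_1,\Upsilon_3$ have mean
zero by (c). Using~\eqref{mix}, \eqref{Fder} and~\eqref{dDet}, we find
\[
\nabla\log\pi_\eps(x)=\frac M\eps\Bigl(\int P\phi\dd\nu_x-x\Bigr)
=-\nabla\Bigl(\frac{F(x)}\eps+\frac12\log\Det K_x\Bigr)+\tO(\eps).
\]
Integrating from $0$ to $x$ yields the formula for $\pi_\eps$.

By Proposition~\ref{p:path}(a) and stationarity, for each $R$ there is an $R'$
with $\mu(|P\phi|>R')\le\PP(\sigma N>R)\le C\e^{-cR^2/\eps}$. This gives the tail
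bound on $\pi_\eps$. In particular a fixed ball has mass at least $\frac12$,
whence $c_\eps\ge c\,\e^{\min F/\eps}$.

Finally, $\nu_x(A)\ge1-\e^{-c/\eps}$ for $x$ close enough to $Pu_-$, by
Lemma~\ref{l:exp}. Conversely, given $\phi\in A$, we have $|x-Pu_-|\le C\rho$ with
probability $1-O(\e^{-c/\eps})$. As $Pu_-$ is a nondegenerate minimum of $F$, we
conclude that $\mu(A)=c_\eps I_-[1+\tO(\eps)]$.
\end{proof}

\subsection{Bounds on the equilibrium potential}

Let $\Sigma_\eps=\{p\in\Sigma:F(p)\le V_*+\eps\ell^2\}$. By~\eqref{grow},
$|\nabla F|\le C\sigma\ell$ on $\Sigma_\eps$, and $\Sigma_\eps$ shrinks to $S$ as
$\eps\to0$. For $p\in\Sigma_\eps$ and $u\in E$, we linearise~\eqref{SPDE} at
$z_p$:
\begin{equation}\label{lin}
\mathrm d\bar y=-(H_p\bar y+\nabla F(p))\dd t+\sqrt{2\eps}\dd W,\qquad
\bar y_0=u-z_p .
\end{equation}
Since $\ip{\nabla F(p)}{e_p}=0$, the process
$\xi_t=\ip{\bar y_t}{\omega_p}/\sigma$ solves
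\begin{equation}\label{xi}
\mathrm d\xi_t=\lambda_p\xi_t\dd t+\sqrt2\,\ip{\omega_p}{\mathrm dW_t}.
\end{equation}
Hence $\xi_\infty=\lim_{t\to\infty}\e^{-\lambda_pt}\xi_t$ is Gaussian with mean
$\xi_0$ and variance $1$, and $\Phi(-\xi_t)$ is a martingale.

\begin{prop}\label{p:h}
If $p\in\Sigma_\eps$ and $\|u-z_p\|\le\sigma\ell^3$, then
$h(u)=\Phi(-\xi_0)+\tO(\sigma)\Phi'(\xi_0)$.
\end{prop}

\begin{proof}
We drop the index $p$. Each variable $\xi_j-\e^{\lambda j}\xi_\infty$ is standard
Gaussian. Outside an event of probability $O(\e^{-c\ell^8})$, these variables and
the $N_j$ for $j\le\ell^2$, as well as $\xi_\infty$, are bounded by $\ell^4$. We
show that then the sign of $\xi_\infty$ decides which ball is hit first, provided
$|\xi_\infty|\ge\sigma\ell^9$. This suffices, because
$\PP(|\xi_\infty|<\sigma\ell^9)=\tO(\sigma)\Phi'(\xi_0)$ and
$\Phi'(\xi_0)\ge\e^{-C\ell^6}$.

Suppose $\xi_\infty\ge\sigma\ell^9$, the other case being symmetric. Put
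\[
\alpha_j=\sigma\lambda^{-1/2}\xi_\infty\e^{\lambda j},\qquad
\beta_j=\sigma\ell^4\e^{\lambda j/4}.
\]
The spectrum of $H_p$ on $e^\perp$ lies above $-\lambda/4$, so
$\|\bar y_j-\alpha_je\|\le C\beta_j$. Fix a small $\eta>0$, and let $j_*=O(\ell)$ be
the last index with $\alpha_j\le\eta$. For $j\le j_*$ we have
$\beta_j=\tO(\sigma^{1/2})$ and $\eps\ell^8\e^{\lambda j}\le C\alpha_j/\ell$. We
claim that $y=\phi-z_p$ satisfies
\begin{equation}\label{ind}
\|y_j-\bar y_j\|_\infty\le C_1\bigl(\alpha_j^2+\eps\ell^8\e^{\lambda j}\bigr)
\qquad\text{for }j\le j_* .
\end{equation}
If this holds for all $i<j$, and $\eta$ and $\eps$ are small in terms of $C_1$,
then $\|y_i-\bar y_i\|_\infty\le\alpha_i$. So $\|y_i\|\le C(\alpha_i+\beta_i)$ with
$C$ independent of $C_1$. By~\eqref{taylor} with $g_0=\nabla F(p)$ and $g=0$,
\[
\|y_j-\bar y_j\|_\infty\le C\sum_{i<j}\e^{\lambda(j-i)}(\alpha_i^2+\beta_i^2),
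\]
which gives~\eqref{ind} for a suitable $C_1$.

Up to time $j_*$ the chain thus stays within $C\eta$ of $\cS$, hence outside
$A\cup B$. Since $e\ge c$ and $\alpha_{j_*}\ge\eta\e^{-\lambda}$, \eqref{ind} shows
that $\phi_{j_*}\ge z+c\eta+w$ for some $z\in\cS$, with $\|w\|=o(1)$. The set
$\cS+c\eta$ is a compact subset of $\cB_+$. By the pathwise Lemma~\ref{l:track},
the chain reaches $B$ before $A$.
\end{proof}

\section{Estimating capacities}\label{s:cap}

\subsection{A two-sided bound}

In the next lemma, $T=1$ and the process is started from $\mu$. We write
$\cE(f)=\eps\int\|\nabla f\|_{L^2}^2\dd\mu$.

\begin{lemma}\label{l:crit}
Let $f$ be regular, with $f=1$ on $A$ and $f=0$ on $B$. For any measurable
$\cW\subset E$,
\[
0\le\cE(f)-\capa\le C(D_1+D_2+D_3),
\]
where $C$ is an absolute constant and
\[
D_1=\int_\cW(f-h)^2\dd\mu,\qquad D_2=\E\bigl[1_\cW(\phi_0)(\cR^f)^2\bigr],\qquad
D_3=\E\bigl[1_{\cW^c}(\phi_0)(\cM^f)^2\bigr].
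\]
\end{lemma}

\begin{proof}
Write $[f]=f(\phi_1)-f(\phi_0)=\cM+\cR$, so that $\cD(f,g)=\frac12\E([f][g])$.
Under time reversal, $[f]$ is odd and $\cR$ is even. For every bounded symmetric
function $\chi$ of $(\phi_0,\phi_1)$, we therefore have
$\E[\chi\cM^2]=\E[\chi([f]^2+\cR^2)]$. Taking $\chi=1$, and then
$\chi=1_{\cW^c}(\phi_0)1_{\cW^c}(\phi_1)$, gives
\[
\cE(f)=\cD(f,f)+\tfrac12\E\cR^2,\qquad\E\cR^2\le2D_2+D_3 .
\]
The function $k=f-h$ vanishes on $A\cup B$. Hence $\cD(h,k)=0$ and
$\cD(f,f)-\capa=\cD(k,k)=\cD(f,k)$. Split $k$ into $k_1=k1_\cW$ and
$k_2=k1_{\cW^c}$. As $\cM$ has conditional mean zero,
\[
\cD(f,k_1)=-\E[k_1(\phi_0)\cR]\le(D_1\,\E\cR^2)^{1/2}.
\]
Since $[k_2]=0$ when both endpoints lie in $\cW$,
\[
\cD(f,k_2)^2\le\E\bigl[1_{\cW^c}(\phi_0)[f]^2\bigr]\,\cD(k_2,k_2)
\le(2D_3+2\E\cR^2)\bigl(2\cD(k,k)+4D_1\bigr).
\]
Together these bounds give $\cD(k,k)\le C(D_1+D_2+D_3)$.
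\end{proof}

\subsection{The test functions}

Let $\chi:H^{-1}\to[0,1]$ be a smooth radial cut-off, equal to $1$ near $0$ and
supported in a ball of small radius $r_1$, to be fixed below. Let $\Phi_\eps$ be
smooth, equal to $\Phi$ on $[-\sigma^{-1/2},\sigma^{-1/2}]$, equal to $0$ or $1$
outside twice this interval, and such that $0\le\Phi_\eps'\le2\Phi'$. For
$\zeta\in\cX$, define
\begin{align*}
\sfs(x,\phi)&=s(x)+\chi(\phi-z_x)\ip{\phi-z_x}{\omega_x},\\
f_\zeta(\phi)&=\Phi_\eps\bigl(-\sfs(x,\phi)/\sigma\bigr),\qquad
x=P\phi+\sigma\zeta/\sqrt M .
\end{align*}
The function $f_\zeta$ is regular. If $|\zeta|\le\ell^2$ and $\rho$ is small,
Lemma~\ref{l:s} shows that it equals $1$ on $A$ and $0$ on $B$. With
$\mathsf D=\nabla_\phi+\nabla_x$, set
\[
\gamma=\sigma\|\nabla f_\zeta\|_{L^2}
=\Phi_\eps'(-\sfs/\sigma)\,\|\mathsf D\sfs\|_{L^2}.
\]
This is a bounded function of $(x,\phi)$. The average of $\cE(f_\zeta)$ over a
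standard Gaussian $\zeta$ is
\[
\bar\cE=\int\!\!\int\gamma^2\,\nu_x(\mathrm d\phi)\,\pi_\eps(x)\dd x .
\]
Let $\cT=\{p+\sigma tv_p:p\in\Sigma_\eps,\ |t|\le\ell\}$. By transversality,
$(p,t)$ are coordinates on $\cT$.

\begin{lemma}[Localisation]\label{l:loc}
The pairs $(x,\phi)$ with $x\notin\cT$ or $\|\phi-z_x\|>\sigma\ell$ contribute at
most $\e^{-c\ell^2}c_\eps I_*$ to $\bar\cE$.
\end{lemma}

\begin{proof}
Restricting the integral to a ball of radius $\sigma$ around a point of $S$ shows
that $I_*\ge c\,\eps^{n/2}\e^{-V_*/\eps}$. By the tail bound in
Proposition~\ref{p:lap}, we may thus assume that $x$ lies in a fixed ball.

Let $G=(\sfs-s)/\sigma$, and use Lemma~\ref{l:exp} with $p=x$. Let $r_2$ be small.
If $\sigma N_*\le r_2$, then $|G|\le|\ip\psi{\omega_x}|+Cr_2N_*$. Otherwise
$|G|\le Cr_1/\sigma\le Cr_1N_*/r_2$. The Gaussian variable $\ip\psi{\omega_x}$ has
variance at most $\frac18$. Choosing $r_2$ and then $r_1$ small, H\"older's
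inequality gives $\int\e^{3G^2}\dd\nu_x\le C\ell^2$. Since
$(a+G)^2\ge\frac7{10}a^2-\frac73G^2$, we obtain for every event $\mathcal G$
\[
\int_{\mathcal G}\gamma^2\dd\nu_x\le
C\ell^2\,\e^{-7s(x)^2/10\eps}\,\nu_x(\mathcal G)^{2/9}.
\]
Now $\nu_x(\|\phi-z_x\|>\sigma\ell)\le\e^{-c\ell^2}$, and
$F+\frac7{10}s^2\ge V_*$ everywhere. It remains to check that
$F+\frac7{10}s^2>V_*+c_1\eps\ell^2$ outside $\cT$, for some $c_1>0$. If this
inequality fails at $x$, then by~\eqref{grow} $x$ is near $S$ and
$|s(x)|+|\nabla F(x)|\le C\sqrt{c_1}\,\sigma\ell$. So $x=p+\sigma tv_p$ with
$p\in\Sigma$, $|t|\le C\sqrt{c_1}\,\ell$ and $F(p)\le V_*+Cc_1\eps\ell^2$. For small
$c_1$, this means $x\in\cT$.
\end{proof}

\begin{lemma}\label{l:en}
We have $\bar\cE=c_\eps I_*[1+\tO(\eps)]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:loc}, it suffices to integrate over $x=p+\sigma tv_p\in\cT$. Fix
$p$, evaluate all coefficients at $p$, and write
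$\Upsilon_k(\sigma,\sigma tv)=\sigma^k\Psi_k$ in Lemma~\ref{l:exp}. On the event
$N_*\le\ell^2$,
\[
\phi=z_p+\sigma\Psi_1+\eps\Psi_2+\tO(\sigma^3),\qquad
\xi:=\ip{\Psi_1}\omega=(1+q)t+\ip\psi\omega .
\]
The complementary event has probability $O(\e^{-c\ell^4})$. It is negligible,
because $F(x)\ge F(p)-C\eps\ell^2$ by~\eqref{Fexp} below. By
Lemma~\ref{l:exp}(c), changing $t$ to $-t$ has the same effect on the law of
$(N_*,\Psi_1,\Psi_2)$ as changing $\Psi_1$ to $-\Psi_1$. We write ``odd'' and
``even'' for polynomials in $(t,\Psi_1,\Psi_2)$ of size $\tO(1)$ that have this
parity under $(t,\Psi_1)\mapsto(-t,-\Psi_1)$.

At $(p,z_p)$ we have $\sfs=0$ and $\nabla_\phi\sfs=\omega$. By~\eqref{ident},
$\kappa:=\nabla_x\sfs=-(v')^*\nabla F(p)=\tO(\sigma)$. Using
$P\omega=\lambda v$, Taylor's formula gives
\begin{align}
\sfs/\sigma&=\xi+t\ip\kappa v+\sigma\cdot\text{even}+\tO(\eps),\notag\\
\|\mathsf D\sfs\|_{L^2}^2&=\lambda\bigl[1+2\ip\kappa v+\sigma\cdot\text{odd}
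+\tO(\eps)\bigr],\notag\\
F(x)/\eps&=F(p)/\eps-\tfrac12(1+q)t^2+\sigma\cdot\text{odd}+\tO(\eps),
\label{Fexp}\\
(\Det K_x)^{-1/2}\dd x&=\sigma|\ip v{\mathbf n}|(\Det K_p)^{-1/2}
\bigl[1+\sigma\cdot\text{odd}+\tO(\eps)\bigr]\dd t\dd\Sigma(p).\notag
\end{align}
By Proposition~\ref{p:lap}, the contribution of the fibre over $p$ is therefore
\[
c_\eps\sigma\,\frac\lambda{2\pi}\,
\frac{|\ip v{\mathbf n}|\,\e^{-F(p)/\eps}}{\sqrt{\Det K_p}}
\int_{-\ell}^\ell\E\Bigl[\e^{(1+q)t^2/2-\xi^2}
\bigl(1+2\ip\kappa v(1-t\xi)+\sigma\cdot\text{odd}+\tO(\eps)\bigr);
N_*\le\ell^2\Bigr]\dd t .
\]
The odd term integrates to zero. In the remaining terms we can remove the
restrictions on $t$ and $N_*$, with an error $O(\e^{-c\ell^2})$. Since
$\ip\psi\omega$ has variance $q$, the weighted density of $(t,\xi)$ is
\[
\frac1{\sqrt{2\pi q}}\exp\Bigl(-\frac{\xi^2}2-\frac{1+q}{2q}(t-\xi)^2\Bigr).
\]
Its total mass is $\sqrt{2\pi/(1+q)}$, and $1-t\xi$ integrates to zero against
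it. As $1+q=|\ip v{\nabla^2Fv}|$, integration over $\Sigma_\eps$ gives the claim.
The part of $I_*$ coming from $\Sigma\setminus\Sigma_\eps$ is
$O(\e^{-c\ell^2})I_*$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:cap}]
We apply Lemma~\ref{l:crit} to $f=f_\zeta$ with $|\zeta|\le\ell^2$, and to
\[
\cW=\{u:\|u-z_p\|<\sigma\ell^3\text{ for some }p\in\Sigma_\eps\}.
\]
Suppose that $p\in\Sigma_\eps$, $\|\phi-z_p\|=\tO(\sigma)$ and
$\xi=\ip{\phi-z_p}{\omega_p}/\sigma+\tO(\sigma)$. Then $x-p=\tO(\sigma)$, so
$\sfs/\sigma=\xi+\tO(\sigma)$ and $\mathsf D\sfs=\omega_p+\tO(\sigma)$. It follows
that $\gamma(\phi)$ is comparable to $\Phi'(\xi)$, and that
\begin{equation}\label{floc}
f(\phi)=\Phi(-\xi)+\tO(\sigma)\gamma(\phi),\qquad
\sigma\nabla f(\phi)=-\Phi'(\xi)\omega_p+\tO(\sigma)\gamma(\phi).
\end{equation}
With Proposition~\ref{p:h}, this gives $D_1=\tO(\eps)\cE(f)$.

To bound $D_2$, fix $\phi_0\in\cW$ and a corresponding $p$. By~\eqref{xi} and
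It\^o's formula,
\[
\cR^f=\bigl[f(\phi_t)-\Phi(-\xi_t)\bigr]_{t=0}^{t=1}
-\sqrt2\int_0^1\ip{\sigma\nabla f(\phi_t)+\Phi'(\xi_t)\omega_p}{\mathrm dW_t}.
\]
On the event $N\le\ell^4$, we have $\|\phi_t-z_p-\bar y_t\|=\tO(\eps)$ for $t\le1$,
so \eqref{floc} applies with $\xi=\xi_t$. The complementary event has probability
$O(\e^{-c\ell^8})\le\eps\gamma(\phi_0)^2$, and the bracket and the integrand are
bounded. It\^o's isometry thus gives
\[
\E_{\phi_0}(\cR^f)^2\le\tO(\eps)\,\E_{\phi_0}\Bigl[\gamma(\phi_0)^2
+\gamma(\phi_1)^2+\int_0^1\gamma(\phi_t)^2\dd t\Bigr].
\]
By stationarity, $D_2=\tO(\eps)\cE(f)$.

By reversibility,
\[
D_3=2\int_0^1\!\!\int\gamma(u)^2\,\PP_u(\phi_t\notin\cW)\,\mu(\mathrm du)\dd t .
\]
If $x\in\cT$ and $\|u-z_x\|\le\sigma\ell$, then
$\PP_u(\phi_t\notin\cW)\le\PP(N>\ell^2)$. By Lemmas~\ref{l:loc} and~\ref{l:en},
the average of $D_3$ over $\zeta$ is at most $\e^{-c\ell^2}c_\eps I_*$.

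Finally, $x\in\cT$ and $\|\phi-z_x\|\le\sigma\ell$ imply $|\zeta|\le C\ell$. So the
values $|\zeta|>\ell^2$ contribute negligibly to $\bar\cE$. Averaging the bounds of
Lemma~\ref{l:crit} over $|\zeta|\le\ell^2$ and using Lemma~\ref{l:en} completes
the proof.
\end{proof}

\section{Uniform bounds on expected first-hitting times}\label{s:hit}

\subsection{Loss of memory}

Adding a deterministic drift $g$ to~\eqref{SPDE} is a Cameron--Martin shift of the
noise. Its density has second moment $\exp(|g|_2^2/2\eps)$, where $|g|_2$ is the
space-time $L^2$-norm. Hence an event of probability at least $\frac12$ with the
drift has probability at least $\frac14\exp(-|g|_2^2/2\eps)$ without it. Also, the
two laws are at total variation distance at most $C|g|_2/\sigma$.

\begin{proof}[Proof of Proposition~\ref{p:hit}]
\emph{Step 1: recurrence.} By Proposition~\ref{p:path}, there is a compact set
$\cK\subset C(\Lambda)$ such that, for every initial condition, $\phi_2$ is within
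$o(1)$ of $\cK$ with probability tending to $1$. A large constant drift, applied
for one unit of time, moves all of $\cK$ above $u_0$, hence into $\cB_+$. So
$\inf_u\PP_u(\hat\tau_B\le T)>0$ for some $T$, and $T_*<\infty$.

Now fix $\eta>0$. The deterministic orbit of a point of $\cK$ either converges to
$u_\pm$ or accumulates at another stationary solution $z$. In the second case, we
apply the constant drift $\eta$ for one unit of time once the orbit is close to
$z$. This brings it strictly above $z$, hence into $\cB_+$. By compactness,
finitely many such drifts steer a neighbourhood of $\cK$ into $A\cup B$ within a
bounded time. It follows that $\sup_Et_{A\cup B}\le C_\eta\e^{C\eta^2/\eps}$. Since
$\sup_{u\in A}\PP_u(\phi_1\notin A)\le\e^{-c/\eps}$, a small $\eta$ gives the bound
on $Qt_{A\cup B}$.

\emph{Step 2: a monotone target.} Let $B^\uparrow$ be the open set of $u$ such
that $u\ge u'$ for some $u'\in B$. It lies in $\cB_+$. By comparison,
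$t^\uparrow=t_{B^\uparrow}$ is a nonincreasing function of the initial condition.
The deterministic time-one image of $\bar B$ is relatively compact in $\cB_+$. By
Lemma~\ref{l:track}, from any point of $B^\uparrow\cup\bar B$ the process lies in
$B$ during a fixed time interval of length $1$, with probability at least
$1-\e^{-c/\eps}$. The strong Markov property now gives, for all $u$,
\begin{equation}\label{cmp}
t_B(u)-C-\e^{-c/\eps}T_*\le\min\{t^\uparrow(u),\E_u\tau_+\}
\le\max\{t^\uparrow(u),\E_u\tau_+\}\le t_B(u).
\end{equation}
Next, for a fixed large $R$ and any initial condition, $\phi_1\ge\sigma X_1-R$ with
probability at least $1-\e^{-c/\eps}$. Monotonicity and Lemma~\ref{l:track},
applied to $\{-R\}\subset\cB_-$, yield
\begin{equation}\label{supA}
\sup_Et^\uparrow\le\sup_At^\uparrow+C+\e^{-c/\eps}T_* .
\end{equation}

\emph{Step 3: comparison within $A$.} Run the solutions $\phi,\phi'$ starting at
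$u,u'\in A$ with the same noise, and let $j_0=\lceil\ell^2\rceil$. With probability
at least $1-\e^{-c/\eps}$, both are in $A$ at all integer times up to $j_0+1$, and
$\|\phi_{j_0}-\phi'_{j_0}\|\le\eps^3$. Let $\tilde\phi$ be obtained from $\phi$ by
adding the drift $\eps^2$ during $[j_0,j_0+1]$. By~\eqref{taylor} and the Lipschitz
bound on its remainder, with probability at least $1-\e^{-c/\eps}$,
\[
\tilde\phi_{j_0+1}-\phi'_{j_0+1}\ge c\,\eps^2-C\eps^3-C\rho\,\eps^2>0
\]
pointwise, provided $\rho$ is small. The laws of $\phi_{j_0+1}$ and
$\tilde\phi_{j_0+1}$ are at total variation distance $O(\eps)$. Hence
\begin{align*}
t^\uparrow(u)&\le j_0+1+\E\,t^\uparrow(\tilde\phi_{j_0+1})+C\eps T_*\\
&\le j_0+1+\E\,t^\uparrow(\phi'_{j_0+1})+C\eps T_*
\le j_0+1+t^\uparrow(u')+C\eps T_* .
\end{align*}
Together with~\eqref{cmp} and~\eqref{supA}, this proves the claim for $u\in A$. By
Lemma~\ref{l:track}, a solution starting at $u\in\cB_-$ is in $A$ at a fixed
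integer time, without having met $B$, with probability at least
$1-\e^{-c/\eps}$. This gives the general case.
\end{proof}

\subsection{Dependence on the parameter}\label{s:par}

Replace $U$ by $U_\beta$ with $|\beta|$ small. The constants in
Proposition~\ref{p:path} and Lemma~\ref{l:exp} depend only on bounds on the
potential and on the convexity in~\eqref{defF}, so they are uniform in $\beta$. A
compact subset of $\cB_\pm$ remains in the corresponding basin for small $\beta$.
We can therefore keep fixed the choices made in Lemma~\ref{l:track}, the finitely
many drifts in Step~1 above, and the segments in the proof of Lemma~\ref{l:s}.

In particular, \eqref{Psi} holds for $U_\beta$ on the same set $\cN'$. Evaluating
it on $S$ gives $\limsup_{\beta\to0}V_*(\beta)\le V_*(0)$. By compactness, the
transition states of $U_\beta$ then lie in any given neighbourhood of $\cS$ when
$\beta$ is small. The first bound in~\eqref{grow} follows from~\eqref{Psi} with a
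uniform constant. The second persists by continuity if $\chi_0$ and $s_1$ are kept
fixed. Finally, the proof of Proposition~\ref{p:h} only needs the distance from
$z_p$ to $\cS$ to be small compared with the fixed number $\eta$, and this holds
on $\Sigma_\eps$ for small $\beta$ and $\eps$. All estimates are thus uniform, which
completes the proof of Theorem~\ref{main}.

\appendix
\section{Proof of the pathwise bounds}\label{app}

We prove Proposition~\ref{p:path}. If $d=1$, let
$N=1+\sup_{t\le1}\|X_t\|_\infty$. Then $w=\phi-\sigma X$ solves the classical
equation $(\partial_t-\Delta)w=\sigma X-U'(\sigma X+w)+g-mP\phi$. The maximum
principle gives
$\frac{\mathrm d}{\mathrm dt}\|w\|_\infty\le-c\|w\|_\infty^3+C_R$, whence (a).
Part (b) follows from the contraction principle with parameters.

Let $d\in\{2,3\}$. We use the transformation of~\cite{JP}, keeping track of
$\sigma$, allowing initial data in $E$, and adding a bound that is uniform in these
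data. We work with the regularised equation and omit $\delta$. All constants are
independent of $\delta$. We write $\cL=\partial_t+\cA$, use $\prec$ and $\circ$ for
the paraproduct and the resonant product, and write $\alpha-$ for an exponent
that can be taken arbitrarily close to $\alpha$.

\paragraph{Stochastic input.}
Let $X^{(2)}=X^2-a$, and let $Y^{(2)},Y^{(3)}$ be the stationary solutions of
$\cL Y^{(2)}=X^{(2)}$ and $\cL Y^{(3)}=X^3-3aX$. As $\delta\to0$, the following
objects converge in $C([0,1];\cC^{\alpha-})$, with all moments
(\cite[Theorem~1.1]{MWX}, \cite[Section~2]{JP}):
\[
\begin{array}{c|cccccccc}
&X&X^{(2)}&Y^{(2)}&Y^{(3)}&Y^{(3)}\!\circ\!X&Y^{(2)}\!\circ\!X^{(2)}\!-b&
|\nabla Y^{(2)}|^2\!-b&Y^{(3)}\!\circ\!X^{(2)}\!-3bX\\\hline
\alpha&-\frac12&-1&1&\frac12&0&0&0&-\frac12\\
\text{degree}&1&2&2&3&4&4&4&5
\end{array}
\]
Moreover, $Y^{(2)}$ and $Y^{(3)}$ converge in $C^{1/8}([0,1];L^\infty)$. Let $N$ be
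one plus a fixed multiple of the sum of all these norms, each raised to the power
$1/\text{degree}$. An object of degree $k$ lies in the Wiener chaoses of order at
most $k$, so hypercontractivity gives Gaussian tails for $N$, uniformly in
$\delta$. We now multiply each object by $\sigma^{\text{degree}}$, and $b$ by
$\sigma^4$, without changing notation. The objects become monomials in $\sigma N$
with bounded coefficients, invariant under $(\sigma,W)\mapsto(-\sigma,-W)$.

\paragraph{The transformed equation.}
Put $\theta=3Y^{(2)}$, $Y=Y^{(3)}$ and $G=\e^\theta Y$, and let $y$ solve
\[
\cL y=3GX^{(2)}-9b(\e^\theta X+G),\qquad y_0=G_0\prec\theta_0 .
\]
Writing $\phi=X-Y+\e^{-\theta}(w+y)$, a direct computation gives
\begin{align*}
\cL w={}&-2\nabla\theta\cdot\nabla w-2(\nabla\theta\cdot\nabla y-9bG)
+(|\nabla\theta|^2-9b-\theta)(w+y)\\
&+\e^\theta\bigl[2\phi+J+g-mP\phi-3X(\phi-X)^2-(\phi-X)^3\bigr].
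\end{align*}
To control the coefficients, we use the paraproduct and paralinearisation
estimates, and the fact that $(f\prec k)\circ l-f\,(k\circ l)$ has the sum of the
three regularities when this sum is positive, $f$ has regularity in $(0,1)$, and
the regularities of $k$ and $l$ have negative sum~\cite{BCD,GIP}.

Paralinearisation gives $G=\e^\theta\prec Y+G\prec\theta$ up to a term in
$\cC^{3/2-}$. By the commutator estimate, $G\circ X^{(2)}$ equals
$\e^\theta(Y\circ X^{(2)})+G(\theta\circ X^{(2)})$ up to a bounded function. The
divergent parts of these two terms are $3b\,\e^\theta X$ and $3bG$. Hence
$\cL y-G\prec\cL\theta\in\cC^{-1/2-}$. Since $G$ is $\frac18$-H\"older in time, the
commutator estimate between the heat semigroup and the
paraproduct~\cite[Section~2]{MW} gives $y-G\prec\theta\in\cC^{5/4-}$. A further
application of the commutator estimate shows that
$\nabla\theta\cdot\nabla y-9bG\in\cC^{0-}$. In the same way, $XY$ and
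$XY^2=X(2Y\prec Y+Y\circ Y)$ lie in $\cC^{-1/2-}$. We arrive at
\begin{equation}\label{weq}
\cL w=-2\nabla\theta\cdot\nabla w-\e^{-2\theta}w^3+Z_2w^2+Z_1w+Z_0
+\e^\theta(g-mP\phi).
\end{equation}
The coefficients $\theta,y\in C([0,1];\cC^{1-})$ and
$Z_i\in C([0,1];\cC^{-1/2-})$ converge as $\delta\to0$. They are smooth functions
of $\sigma N$, with locally bounded derivatives.

\paragraph{Local theory.}
Let $\gamma$ be slightly larger than $1$, and use the norm
\[
\sup_t\bigl(t^{3/10}\|w_t\|_\infty+t^{3/10+\gamma/2}\|w_t\|_{\cC^\gamma}\bigr).
\]
The cubic term in~\eqref{weq} is then $O(t^{-9/10})$ in $L^\infty$. The terms with
$Z_i$ are $O(t^{-17/20-})$ in $\cC^{-1/2-}$, and the gradient term is
$O(t^{-4/5-})$ in $\cC^{0-}$. After convolution with the heat semigroup, each
gains a positive power of $t$. So \eqref{weq} is solved by contraction on a time
interval that depends only on bounds for the data, including $w_0\in E$. The
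solution is continuous with values in $E$, and depends smoothly on all data, with
bounded derivatives.

\paragraph{The uniform bound.}
Let $|\sigma|N+\|g\|_\infty\le R$, and suppose that $\|w_{t_0}\|_\infty\le r$ with
$r$ large. While $\|w\|_\infty\le2r$, the last term in~\eqref{weq} is bounded by
$C_1r$. Let $w^+=r(1+p)$ solve~\eqref{weq} with this term replaced by $C_1r$ and
with $p_{t_0}=0$, on an interval of length $\tau=c_0r^{-2}$. Then
\[
(\partial_t-\Delta)p=-r^2\e^{-2\theta}(1+p)^3-2\nabla\theta\cdot\nabla p
+rZ_2(1+p)^2+(Z_1-1)(1+p)+Z_0/r+C_1 .
\]
We estimate $p$ in the norm
$\sup_t(\|p_t\|_\infty+\tau^{\gamma/2}\|p_t\|_{\cC^\gamma})$, as long as this norm is
at most $\frac12$. In a product $Z_if$, the term $f\prec Z_i$ is bounded in
$\cC^{-1/2-}$ by $C\|f\|_\infty$. The rest is bounded in $L^\infty$ by a H\"older
norm of $f$ of order slightly above $\frac12$, hence by $C\tau^{-1/4-}$. By the
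Schauder estimates, the terms with $Z_i$ contribute
$O(r\tau^{3/4-})$, and the gradient term $O(\tau^{1/2-})$. Both tend to $0$ as
$r\to\infty$, and so does the contribution of $C_1$. The cubic term contributes
$O(c_0)$.

For $c_0$ small and then $r$ large, the norm of $p$ therefore stays below
$\frac14$. Since the cubic term is pointwise at most $-cr^2$, we also get
$p_{t_0+\tau}\le-c_1$ for some $c_1>0$. The same argument gives a lower solution
$w^-$ starting from $-r$. The regularised coefficients are smooth in space, so
$w^-\le w\le w^+$ by comparison. Thus $\|w\|_\infty\le2r$ on the interval, and
$\|w_{t_0+\tau}\|_\infty\le(1-c_1)r$. Iterating over a geometric sequence of
levels $r$ gives
\[
\|w_t\|_\infty\le C_Rt^{-1/2},\qquad0<t\le1,
\]
whatever the initial condition. This excludes explosion and proves (a). It also
shows that, for bounded data, a bounded number of steps of the local theory
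covers $[0,1]$, which proves (b). All these statements pass to the limit
$\delta\to0$, by continuity of the local solution in the data. \qed

\end{document}
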